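# The weight six compactly supported Euler characteristic of moduli spaces of curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit formula, in terms of polygamma series, for the weight six compactly supported $\mathbb S_n$-equivariant Euler characteristics of $\mathcal M_{g,n}$, for all $g$ and $n$. The same computation determines every representation $H^6(\overline{\mathcal M}_{g,n})$.

## 1. Introduction

The weight $k$ part of $H_c^\bullet(\mathcal M_{g,n})$ is computed by a complex of graphs decorated by the groups $H^{\le k}(\overline{\mathcal M}_{g',n'})$. It vanishes for odd $k\le 9$ [AC, BFP]. Its Euler characteristic has been found in weights zero [CFGP], two [PW1], eleven [PW2] and thirteen [CLPW], each time starting from a presentation of $H^k(\overline{\mathcal M}_{g,n})$.

Such a presentation also exists for $k=4$ [Po, CLP]. For $k=6$, even the Betti numbers were not known in general. Here we extend the weight two formula of Payne and Willwacher to weight six, without using a presentation.

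### 1.1. Statement of main result

Let $\chi^{\mathbb S}$ denote the equivariant Euler characteristic, written in the power sums $p_\ell$, and put
$$\omega_k=\sum_{2g+n\ge3}\chi^{\mathbb S}\big(\mathrm{gr}^W_kH_c^\bullet(\mathcal M_{g,n})\big)\hbar^g .$$
Following [PW1], set
$$P_\ell=1+p_\ell,\qquad Z_\ell=\frac1\ell\sum_{d\mid\ell}\mu(\ell/d)\frac{P_d}{\hbar^d},\qquad u_\ell=\ell\hbar^\ell(1-\hbar^\ell).$$
Let $\psi^{(0)}(z)=-\sum_{j\ge1}\frac{B_j}{j}(-z)^{-j}$, with $B_1=-\frac12$. For $m\geq 1$, let $\psi^{(m)}$ be the $m$th derivative of $\psi^{(0)}+\log z$. The series
$$G_\ell(a)=\exp\Big(a\log(u_\ell Z_\ell)+\sum_{m\ge1}\psi^{(m-1)}(-Z_\ell)\frac{a^m}{m!}\Big)$$
is Stirling's expansion of $(-u_\ell)^a\Gamma(a-Z_\ell)/\Gamma(-Z_\ell)$. It satisfies $G_\ell(a+1)=u_\ell(Z_\ell-a)G_\ell(a)$.

Introduce variables $z_1,z_2,\dots$. Define a functional $\langle-\rangle$, linear over series in $\hbar$ and the $p_\ell$, by
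$$\Big\langle\exp\sum_\ell a_\ell z_\ell\Big\rangle=\prod_\ell G_\ell(a_\ell).\tag{1}$$
Put $y_\ell=e^{z_\ell}$ and $\xi_j=\sum_{k\geq 1}\frac{\mu(k)}kz_{jk}$. **Throughout, $s_\lambda$ is the Schur function whose power sums are the $\xi_j$.**

Let $L$ be one more variable. The plethysm $p_n\circ-$ sends $\hbar,L,p_\ell,z_\ell$ to $\hbar^n,L^n,p_{n\ell},z_{n\ell}$. We write $h_n$ for the complete symmetric functions, $\operatorname{Exp}f=\sum_n h_n\circ f$, and $\operatorname{Log}$ for the inverse of $\operatorname{Exp}$.

Define $\Theta_g$ modulo $L^4$ to have constant term $1$ and the following coefficients.

| $g$ | $L$ | $L^2$ | $L^3$ |
|---|---|---|---|
| $0$ | $-s_2$ | $1+s_{31}$ | $-s_2-s_{33}-s_{411}$ |
| $1$ | $-s_1$ | $s_{11}+s_3-s_4$ | $-1+s_1-s_{11}-s_{111}-s_{31}+s_{51}$ |
| $2$ | $0$ | $0$ | $-s_{22}-s_6$ |
| $3$ | $1$ | $s_3$ | $-s_2-s_{21}-s_5$ |
| $4$ | $1$ | $1+s_2+s_3$ | $-1-s_1-s_2+s_3$ |
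| $5$ | $1$ | $1+s_1+s_2+s_3$ | $s_2+s_3+s_4$ |
| $6$ | $1$ | $2+s_1+s_2+s_3$ | $1+s_1+s_2+2s_3+s_4$ |
| $7$ | $1$ | $2+s_1+s_2+s_3$ | $2+s_1+2s_2+2s_3+s_4$ |
| $8$ | $1$ | $2+s_1+s_2+s_3$ | $2+2s_1+2s_2+2s_3+s_4$ |
| $\ge9$ | $1$ | $2+s_1+s_2+s_3$ | $3+2s_1+2s_2+2s_3+s_4$ |

Finally, define $A_k$ and $T_k$ for $k=1,2,3$ by
$$1+\sum_{k=1}^3 A_kL^k\equiv(1-\hbar)\operatorname{Exp}(Ls_1+Ls_2)\sum_{g\ge0}\Theta_g\hbar^g \pmod{L^4},$$
$$T_k=\frac{y_1A_k}{\hbar(1-\hbar)}-\frac{P_1}{\hbar}(s_1+\dots+s_{k+1})+\xi_k .$$
Each $A_k$ is a polynomial, of degree $3k$ in $\hbar$.

**Theorem 1.1.** *Let*
$$N_1=\langle T_1\rangle,\qquad N_2=\langle T_2+h_2\circ T_1\rangle,\qquad N_3=\langle T_3+T_1T_2+h_3\circ T_1\rangle .$$
*Then*
$$\boxed{\ \omega_6=\hbar\Big(N_3-N_1N_2+\frac{N_1^3-p_3\circ N_1}{3}\Big)+\hbar+\frac{p_1^2+p_2}{2}.\ }$$
*This is the coefficient of $L^3$ in the congruence*
$$\omega_2L+\omega_4L^2+\omega_6L^3\equiv\hbar\operatorname{Log}\big\langle\operatorname{Exp}(LT_1+L^2T_2+L^3T_3)\big\rangle+R\pmod{L^4},\tag{2}$$
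*where $R=(L+L^3)\frac{p_1^2+p_2}2+L^2\frac{p_1^2-p_2}2-L^2+\hbar(L^2+L^3)$.*

The formula is a finite expression. Each $N_k$ is a finite combination of brackets
$$\Big\langle f(\xi_1,\dots,\xi_6)\prod_\ell y_\ell^{a_\ell}\Big\rangle=f(\partial_{\tau_1},\dots,\partial_{\tau_6})\prod_\ell G_\ell\Big(a_\ell+\sum_{j\mid\ell}\tfrac j\ell\,\mu(\ell/j)\,\tau_j\Big)\Big|_{\tau=0},$$
where $f$ has degree at most six and the integers $a_\ell\geq0$ satisfy $\sum\ell a_\ell\le3$. Thus only $\psi^{(0)},\dots,\psi^{(5)}$ occur. In fixed genus, $\omega_6$ is a polynomial in the $P_\ell^{\pm1}$ and the six series $\sum_k\frac{\mu(k)}k\log P_{jk}$, $j\le6$.

### 1.2. Relations to earlier work

The coefficient of $L$ in (2) is the main theorem of [PW1]; see §5. We derive (2) from the formula of Getzler and Kapranov, using their interpretation of it as a formal integral [GK]. The gamma quotients $G_\ell$ appear in [PW1], following Songhafouo Tsopméné and Turchin. For a related treatment of weight zero, see [Bo].

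Most of the work lies in the table, which records the part of weight at most six of the *ordinary* cohomology of $\mathcal M_{g,n}$. The rows $g\le4$ and parts of rows $5$ and $6$ follow from known computations, some of them computer assisted [B1, B2, BFP, BCPS]. Large genus is covered by Harer stability.

We close the gap between these ranges in two steps. First we combine the secondary stability theorem of Galatius, Kupers and Randal-Williams with tautological relations, an idea taken from [GKRW, §6]. This leaves $\mathcal M_{6,2}$. We treat it by resolving a discriminant, in the spirit of the method of Vassiliev and Gorinov [To].

### 1.3. Numerical computations

**Corollary 1.2.** *The table determines the $\mathbb S_n$-representation $H^6(\overline{\mathcal M}_{g,n})$ for all $g$ and $n$, through formulas (4) and (9) below.*

For $n=0$, the contributions to $\dim H^6(\overline{\mathcal M}_g)$ of the strata of each codimension are as follows.

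| $g$ | codim $0$ | $1$ | $2$ | $3$ | total |
|---|---|---|---|---|---|
| 6 | 1 | 15 | 39 | 56 | 111 |
| 7 | 2 | 21 | 59 | 80 | 162 |
| 8 | 2 | 28 | 82 | 114 | 226 |
| 9 | 3 | 33 | 109 | 151 | 296 |

The first two totals agree with [BCPS]. We use no genus seven data from that paper, so $162$ is an independent check.

## 2. Preliminaries

### 2.1. Notation and conventions

Cohomology has rational coefficients. Let $\pi:\mathcal C\to\mathcal M_g$ be the universal curve and $V=R^1\pi_*\mathbb Q$. Let $V_\lambda$ be the irreducible symplectic local systems, of weight $|\lambda|$. Classes $\kappa_i$ are pulled back from $\mathcal M_g$.

If $M$ is smooth and $\mathbb W$ has weight $k$, then $H^d(M,\mathbb W)$ has weights at least $d+k$. We call it *pure* if only the weight $d+k$ occurs. Put
$$e(M,\mathbb W)=\sum_{d,w}(-1)^d\dim\mathrm{gr}^W_wH^d(M,\mathbb W)\,t^w,\qquad L=t^2.$$
By [AC] and the weight spectral sequence, the weights $1,3,5$ do not occur in $H^\bullet(\mathcal M_{g,n})$. Hence they do not occur in $H^\bullet(\mathcal C^n)$ or $H^\bullet(\mathcal M_g,V_\lambda)$. Unless stated otherwise, we discard weights above six and work over $\mathbb Q[L]/L^4$.

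### 2.2. Marked points and local systems

Let $F_g$ be the sum over stable $n$ of the equivariant versions of $e(\mathcal M_{g,n})$, written in power sums $x_n$. Change variables by
$$x_1=\frac{\operatorname{Exp}(L\xi_1)-1}{L}=s_1+Ls_2+L^2s_3+\cdots,\qquad x_n=p_n\circ x_1.\tag{3}$$
Add unstable terms by setting $\widetilde F_g=F_g$ for $g\ge2$, and
$$\widetilde F_1=F_1+1-L^3,\qquad \widetilde F_0=F_0+\frac1{1-L^2}+\frac{x_1}{1-L}+\frac{x_1^2}{2(1-L)}+\frac{x_2}{2(1+L)}.$$
The meaning of the table is the following statement, proved in §3.

**Theorem 2.1.** *For every $g\geq0$,*
$$\widetilde F_g\equiv\operatorname{Exp}\big((1+L)s_1+Ls_2\big)\,\Theta_g\pmod{L^4}.\tag{4}$$

Until the end of §3 we take (4) as the definition of $\Theta_g$, and compute it.

For $g\ge2$, the Poincaré dual of Getzler's formula for relative configuration spaces [Ge] reads
$$F_g=e\big(\mathcal M_g,\operatorname{Exp}((1-V+L)\xi_1)\big).$$
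Littlewood's identity turns this into
$$\Theta_g=e\big(\mathcal M_g,\operatorname{Exp}(-V\xi_1-Ls_2)\big)=\sum_\lambda(-1)^{|\lambda|}e(\mathcal M_g,V_{\langle\lambda\rangle})\,s_{\lambda'}.\tag{5}$$
Here $V_{\langle\lambda\rangle}$ is the universal symplectic character. It equals $V_\lambda$ if $\lambda$ has at most $g$ rows. Otherwise it is $0$ or $\pm L^jV_\nu$, by the modification rules [KT].

The stable cohomology of $\mathcal M_{g,n}$ is freely generated by the $\kappa$ and $\psi$ classes [MW, Lo]. So the stable series is $F_\infty=\operatorname{Exp}\big((L+x_1)/(1-L)\big)$, and
$$\Theta_\infty=(1+L+2L^2+3L^3)\big(1+L^2(s_1+s_2+s_3)+L^3(s_1+s_2+s_3+s_4)\big).$$
This is the last row of the table.

### 2.3. Results from the literature

Let $\mathcal M_g^1$ be the moduli space of curves with a point and a nonzero tangent vector. Abbreviate $H^d(g,k)=H^d(\mathcal M^1_g,V^{\otimes k})$.

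Harer stabilization gives restriction maps $H^d(g,k)\to H^d(g-1,k)$. These are morphisms of mixed Hodge structures, since they come from restriction to the link of a boundary stratum across which $V$ extends. A class is *stable* if it comes from the limit $H^d(\infty,k)$. We use the following facts.

**(A)** [Lo, Kaw] The group $H^d(\infty,k)$ is pure, and vanishes for $d+k$ odd. The $\mathbb Q[\kappa_1,\kappa_2,\dots]$-module $H^\bullet(\infty,1)$ is free on classes $m_j$ of degree $2j-1$, for $j\ge1$. Here $m_j$ is the $V$-component of $\psi^j$ on the universal curve.

**(B)** [CL, CLP] The group $W_dH^d(\mathcal M_{g,n})$ is spanned by monomials in $\kappa$ and $\psi$ classes if $g\in\{5,6\}$ and $n\le5$, or if $g=7$ and $n\le3$.

**(C)** (Johnson; see [H].) For $g\ge3$, we have $H^1(g,k)=\operatorname{Hom}_{\mathrm{Sp}}(\Lambda^3V,V^{\otimes k})$, compatibly with restriction. Also $H^1(\mathcal M_g,V_\lambda)=0$ unless $\lambda=(1^3)$, in which case it is one-dimensional and pure. In genus two, $\dim H^1(2,1)=1$ [Mo].

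**(D)** [Kab] For $g\ge3$, the weights of $H^2(\mathcal M_g,V_\lambda)$ lie in $\{|\lambda|+2,|\lambda|+3\}$.

**(E)** We have $H^d(\mathcal M_4,V)=0$ for $d\le3$ [WZ], and $H^3(4,0)=0$ [GKRW, §6]. The groups $H^{\le4}(\mathcal M_5)$ are pure, and $\dim H^4(\mathcal M_5)=1$ [BW].

**(F)** Write $\sum K_i\tau^i=\exp(-5\kappa_1\tau-180\kappa_2\tau^2-13260\kappa_3\tau^3)$. For $n=0,1,2$, the class
$$\rho_n=[\tau^3]\Big(\sum K_i\tau^i\Big)\prod_{i=1}^n\big(-1+12\psi_i\tau+360\psi_i^2\tau^2+25920\psi_i^3\tau^3\big)$$
vanishes on $\mathcal M_{8-n,n}$. Up to a scalar, it is the restriction of the degree three relation of [PPZ] with all $a_i=1$.

Purity descends from $\mathcal M^1_g$ to $\mathcal M_g$: if $H^{\le d}(g,k)$ is pure, then so is $H^{\le d}(\mathcal M_g,V^{\otimes k})$. Indeed, the Gysin sequence gives purity on $\mathcal M_{g,1}$ by induction on $d$, and $\pi^*$ is injective.

## 3. Ordinary cohomology in weights at most six

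### 3.1. Genus at most five

*Genus zero.* For $n\geq 3$, the configuration space of $\mathbb P^1$ is a $\mathrm{PGL}_2$-bundle over $\mathcal M_{0,n}$. Hence $\widetilde F_0=\operatorname{Exp}((1+L)\xi_1)/(1-L^2)$; the added terms are those with $n\le2$. So $\Theta_0=\operatorname{Exp}(-Ls_2)/(1-L^2)$, which is row $0$.

*Genus one.* Dividing by translations gives
$$F_1=e\Big(\mathcal M_{1,1},\frac{\operatorname{Exp}((1-V+L)\xi_1)-1}{1-V+L}\Big),\qquad \frac1{1-V+L}=\sum_{k\geq0} V_k.$$
By Eichler–Shimura, $e(\mathcal M_{1,1},V_k)$ is $1$ for $k=0$, is $-L^3$ for $k=2$, and vanishes modulo $L^4$ otherwise. Hence $e(\mathcal M_{1,1},V_m\sum_kV_k)$ equals
$$1-L^3,\quad L-L^3,\quad L^2-L^3,\quad L^3\qquad\text{for } m=0,1,2,3,$$
and vanishes for $m\geq4$. The modification rules give
$$\operatorname{Exp}(-V\xi_1-Ls_2)=(1-L^2s_4+L^3s_{51})-V_1(s_1-Ls_3)+V_2(s_{11}-Ls_{31})-V_3s_{111}+\cdots,$$
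where the omitted terms are multiples of $L^jV_m$ with $j+m\ge4$. This yields row $1$.

*Genus two to five.* A term of (5) with $|\lambda|\ge5$ can contribute only through $H^0$ with $|\lambda|=6$, or through $H^1$ with $|\lambda|=5$. In genus two, local systems of odd weight have no cohomology. Together with (C), this leaves two cases:

- in genus two, $V_{\langle1^6\rangle}=-L^3$ contributes $-L^3s_6$;
- in genus three, $V_{\langle1^5\rangle}=-LV_{111}$ contributes $-L^3s_5$.

The terms of $\Theta_g$ of degree at most $n$ are determined through (4) by the spaces with at most $n$ marked points. Their Euler characteristics are known for $g\le4$, $n\le4$ [B1, B2, BFP, BCPS], and for $g=5$, $n\le3$ [BCPS, Theorem 1.2]. Substituting them gives rows $2$ to $5$, except for the terms of degree four in genus five.

For those terms, (C) shows that only $W_6H^2(\mathcal M_5,V_\lambda)$ with $|\lambda|=4$ matters. By (B), the group $W_6H^6(\mathcal C^4)$ is spanned by monomials of degree three in $\kappa$, $\psi$ and diagonal classes. The diagonals in a monomial partition the four points into blocks.

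Project to the traceless part of $V^{\otimes4}$. This kills a monomial having a singleton block decorated by $1$ or $\psi$, or an undecorated block of size two. Every other block has degree at least two, so only the small diagonal survives. It is $\mathbb S_4$-invariant. Therefore only $\lambda=(1^4)$ occurs, with dimension at most one.

This group is nonzero. For $g\geq5$, the module $\Lambda^2V_{111}$ contains $V_{1^4}$, while the kernel of the cup product on $\Lambda^2H^1$ of the Torelli group is $V_{22}\oplus\mathbb Q$ [H, §10]. So the square of the Johnson class has a nonzero component in $W_6H^2(\mathcal M_5,V_{1^4})$. This gives the term $L^3s_4$ and completes row $5$.

### 3.2. Secondary stability

There is a long exact sequence
$$\cdots\to R^d(g,k)\to H^d(g,k)\to H^d(g-1,k)\to R^{d+1}(g,k)\to\cdots\tag{6}$$
of relative cohomology groups. Put $r(g,d,k)=\dim R^d(g,k)$.

**Theorem 3.1** ([GKRW, Theorems A and B, and their twisted extension]).

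1. *If $5d<4(g-k)$, then $r(g,d,k)\le r(g-3,d-2,k)$.*
2. *We have $r(g,d,0)=0$ for $3d<2g$. Moreover $r(7,5,0)=0$ and $r(9,6,0)=1$.*

The shift by $k$ in (1) arises as follows. Taken over all $g$ and $k$, the twisted chains form an $E_2$-algebra. By the connectivity of the splitting complex [GKRW, §3], it has cells only in degrees $d\ge g-1$. The part with $k$ tensor factors is therefore built from free modules over the untwisted part, on generators with $d\ge\max(0,g-k)$. So (1) follows from its case $k=0$.

**Lemma 3.2.** *The number $r(g,d,k)$ vanishes in each of these ranges:*

- *$g\ge8$ and $d+k\le6$, except for $(g,d,k)=(9,6,0),(8,6,0),(8,5,1)$;*
- *$g=7$, and either $d+k\le5$, or $d+k=6$ with $k\ge3$;*
- *$g=6$, $k=1$ and $d\le3$.*

*Furthermore $r(8,5,1)\le r(5,3,1)\le1$.*

*Proof.* For $k=0$, use part (2) of Theorem 3.1. For $k\ge1$, iterate part (1). In the stated ranges one reaches either a negative degree or one of
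$$r(1,0,1),\quad r(2,0,2),\quad r(4,0,4),\quad r(4,1,3).$$
The first three vanish by symplectic invariant theory. The last vanishes by (C), since the four standard maps $\Lambda^3V\to V^{\otimes3}$ remain independent in genus three. Finally, $r(8,5,1)\le r(5,3,1)\le r(2,1,1)\le1$, again by (C). ∎

In particular, $H^d(6,k)=H^d(\infty,k)$ for $d+k\le4$.

**Lemma 3.3.** *We have $r(8,6,0)\le1$.*

*Proof.* By Theorem 3.1, (6) and (E),
$$r(8,6,0)\le r(5,4,0)\le\dim H^4(5,0).$$
We first show that $H^{\le3}(5,1)$ is stable. By Lemma 3.2, this holds in degrees at most two, and the two-dimensional space $H^3(\infty,1)$ injects into $H^3(5,1)$. Since $H^2(5,1)=0$, the sequence (6) gives
$$\dim H^3(5,1)\le1+\dim H^3(4,1)-\dim H^2(4,1).$$

Consider the Leray spectral sequence of $\mathcal M^1_4\to\mathcal M_4$ with coefficients in $V$. The fibre has cohomology $\mathbb Q,V,V(-1),\mathbb Q(-2)$. By (C) and (E), the only term in total degree two is the line $E_2^{0,2}$, and the only term in total degree three is $H^2(\mathcal M_4,V^{\otimes2})$. The latter is pure by (D), so it has dimension two by row $4$. Thus $\dim H^3(4,1)-\dim H^2(4,1)\le1$, and $H^3(5,1)$ is stable.

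It follows that $H^{\le3}(\mathcal M_5,V)$ is pure. By (E), so is $H^{\le4}(\mathcal M_{5,1})$. In particular $H^3(\mathcal M_{5,1})=0$, and hence
$$H^4(5,0)=H^4(\mathcal M_{5,1})/\psi H^2(\mathcal M_{5,1}).$$
By (B), this space is spanned by $\kappa_1^2$ and $\kappa_2$. These are proportional by (E). ∎

### 3.3. Genus at least seven

**Proposition 3.4.** *Let $d+k\le6$. Suppose that $g\ge7$, or that $g=6$ and $k\ge3$. Then $H^d(\infty,k)\to W_6H^d(g,k)$ is surjective. It is injective except for $(g,d,k)=(8,6,0),(7,6,0),(7,5,1)$, where the kernel has dimension $1,2,1$ respectively.*

*Proof.* The three exceptional groups of Lemma 3.2 have dimension at most one. For each of them, we exhibit a stable class that is nonzero in genus $g$ and zero in genus $g-1$.

*The case $(9,6,0)$.* Stable classes inject in genus nine, and $K_3=-\rho_0$ vanishes in genus eight. So $K_3$ spans the kernel of $H^6(\infty,0)\to H^6(8,0)$.

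*The case $(8,6,0)$.* The class
$$\pi_*(\psi\rho_1)=-12K_3+150\kappa_1^3-3960\kappa_1\kappa_2+25920\kappa_3$$
vanishes in genus seven. It is not a multiple of $K_3=-\frac{125}6\kappa_1^3+900\kappa_1\kappa_2-13260\kappa_3$, so it is nonzero in genus eight.

*The case $(8,5,1)$.* The $V$-component of $\rho_1$ is $12K_2m_1+360K_1m_2+25920m_3$. It vanishes in genus seven. It is nonzero in genus eight by (A) and Lemma 3.2.

Thus each exceptional $R^d(g,k)$ injects into $H^d(g,k)$, and its image consists of stable classes. By (6), all the relevant restriction maps are isomorphisms for $d+k\le5$. For $d+k=6$, their kernels consist of stable classes, and the stated dimensions follow.

It remains to prove surjectivity for $d+k=6$. For $k=5,6$, it follows from (C) and invariant theory.

For $k\leq4$, note that $H^d(g,k)$ is a quotient of $H^6$ of the $k$th fibre power of the punctured universal curve over $\mathcal M_g^1$. Suppose that $g=7$ and $k\le2$, or that $g=6$ and $k\in\{3,4\}$. By (B), the weight six part of this $H^6$ is spanned by monomials in $\kappa$, $\psi$ and diagonal classes. These are stable.

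Now induct upwards on $g$. A class in $W_6H^d(g,k)$ restricts to a stable class in genus $g-1$. It therefore differs from a stable class by an element of the kernel of restriction, which is stable as well. ∎

To translate this into the table, put $\Phi_g=\operatorname{Exp}(Ls_2)\Theta_g$. Modulo $L^4$, this is a polynomial in the $\xi_j$. We have
$$\Psi_g:=e\big(\mathcal M_g^1,\operatorname{Exp}(-V\xi_1)\big)=(1-L)\big(1+L+\partial_{\xi_1}\big)\Phi_g .$$
The operator on the right is invertible on polynomials and preserves degree. The degree $k$ part of $\Psi_g$ is $(-1)^k$ times the equivariant Euler characteristic of $H^\bullet(g,k)\otimes\mathrm{sgn}$.

By Proposition 3.4, the difference $\Psi_g-\Psi_\infty$ equals $0$, $-L^3$ and $-L^3(2+s_1)$ for $g\ge9$, $g=8$ and $g=7$ respectively. Hence $\Theta_g-\Theta_\infty$ equals $0$, $-L^3$ and $-L^3(1+s_1)$. These are the last three rows.

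In genus six, Lemma 3.2 and Proposition 3.4 show in the same way that
$$\Theta_6-\Theta_\infty\ \text{ is divisible by } L^3 \text{ and has degree at most two.}\tag{7}$$

### 3.4. Genus six

**Proposition 3.5.** *We have $\mathrm{gr}^W_6H^5(\mathcal M_{6,2})=0$. The group $W_6H^6(\mathcal M_{6,2})$ is the quotient of the $14$-dimensional space of degree three polynomials in $\kappa_i,\psi_1,\psi_2$ by four invariant relations and one anti-invariant relation.*

*Proof.* **Upper bound.** The polynomials span by (B). Two relations come from $\mathcal M_6$ [F]. Another is $\rho_2$, which involves $\psi_1\psi_2$.

On $\mathcal C^2$, the class $\rho_2$ is supported on the diagonal, so $(\psi_2-\psi_1)\rho_2=0$. Pushing forward gives a relation on $\mathcal M_{6,1}$ in which $\psi_1^3$ has coefficient $-10(25920+4320)\neq0$. Its two pullbacks complete a set of five independent relations, of the stated symmetry types. It now suffices to show
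$$\dim W_6H^6(\mathcal M_{6,2})-\dim\mathrm{gr}^W_6H^5(\mathcal M_{6,2})\ge9 .$$

**Reduction to strata.** Let $m$ be the dimension of the ambient smooth stack minus three. For a quotient stack $Y$, put
$$a(Y)=\dim\mathrm{gr}^W_{-2m}H^{BM}_{2m}(Y),\qquad b(Y)=a(Y)-\dim\mathrm{gr}^W_{-2m}H^{BM}_{2m+1}(Y).$$
We must show $b(\mathcal M_{6,2})\geq 9$. The group $H_j^{BM}$ has weights at least $-j$, and proper surjections are surjective on its lowest weight part. For $Z\subset Y$ closed, the localization sequence shows that $a(Y)\leq a(Z)+a(Y\smallsetminus Z)$ and
$$b(Z)\le b(Y)-b(Y\smallsetminus Z)\le a(Z).\tag{8}$$

Decompose $\mathcal M_{6,2}$ into three pieces:

- the open locus $U$ of curves that are not hyperelliptic, trigonal, bielliptic or plane quintics;
- the locus $U'$ of curves of bidegree $(3,4)$ on $\mathbb P^1\times\mathbb P^1$, of codimension two;
- the closed remainder, of codimension three.

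The remainder has at least two components of codimension three, namely the plane quintics and the Maroni special trigonal curves. So it has $b\ge2$.

The locus $U'$ is the complement of an irreducible discriminant in a vector bundle over $[\mathrm{Conf}_2(\mathbb P^1\times\mathbb P^1)/\mathbf G']$, where $\mathbf G'$ is isogenous to $\mathbb G_m\times\mathrm{SL}_2^2$. This bundle has $H^1=0$ and pure $H^2$ of dimension five. So $b(U')\ge4$. By (8), it remains to prove $b(U)\ge3$.

**The open stratum.** Let $X=\mathrm{Gr}(2,5)\subset\mathbb P^9$, let $\mathcal E=\mathcal O(1)^4\oplus\mathcal O(2)$, and let $\mathbf G=\operatorname{Aut}(X,\mathcal E)$. The curves in $U$ are the transverse zero loci of sections $f=(f_1,\dots,f_5)$ of $\mathcal E$. The section is unique up to $\mathbf G$, and its stabilizer is an extension of the automorphism group of the curve by a vector group [Mu; DK, §2].

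Let $Y$ be the quotient by $\mathbf G$ of the space of triples $(f,v_1,v_2)$, where $v_1\neq v_2$ are zeros of $f$ and $f_1,\dots,f_4$ are linearly independent. Let $D\subset Y$ be the locus where $f$ is not transverse. Then $H^\bullet(U)=H^\bullet(Y\smallsetminus D)$. From now on, $m=\dim Y-3$.

The two open conditions defining $Y$ remove loci of codimension at least five. The reductive quotient of $\mathbf G$ is isogenous to $\mathrm{SL}_5\times\mathrm{GL}_4\times\mathbb G_m$. So $H^{\le6}(Y)=H^{\le6}_{\mathbf G}(X^2)$ is pure, with Poincaré series
$$(1-L)^{-4}(1-L^2)^{-4}(1-L^3)^{-2}=1+4L+14L^2+38L^3+\cdots.$$
Thus $b(Y)=38$, and it suffices to prove $a(D)\le35$.

**Generators on the discriminant.** Let $\widetilde D\to D$ be the proper surjection obtained by adding a zero $v$ of $f$ and a quotient line $\ell$ of $\mathcal E_v$ with $\ell\circ df_v=0$. For fixed $(v_1,v_2,v,\ell)\in X^2\times\mathbb P(\mathcal E)$, the conditions on $f$ are linear. Where $v\ne v_1,v_2$ and the conditions are independent, we obtain a smooth open substack $D_0$ of dimension $m+2$.

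We list the dependent cases with $v\ne v_1,v_2$. A locus of codimension $c$ in the base, over which the rank drops by $c'$, gives a stratum of dimension $m+2-c+c'$.

First suppose that $\ell$ is nonzero on $\mathcal O(2)$. After an automorphism of $\mathcal E$, it is the projection to $\mathcal O(2)$. Quadric cones with vertex $v$ show that the conditions are independent unless $v,v_1,v_2$ are collinear. In that case the line lies in $X$, and $(c,c')=(7,5)$.

Now suppose that $\ell$ kills $\mathcal O(2)$, which is one condition. Then the linear form $\ell\circ f$ vanishes on the embedded tangent space $\mathbb T_v=\mathbb P^6$. Such forms define a rational map $X\dashrightarrow\mathbb P^2$. Its fibres and its base locus $X\cap\mathbb T_v$ are irreducible of codimension two. The dependent cases are:

- exactly one $v_i$ lies in $\mathbb T_v$, with $(c,c')=(3,1)$;
- neither does, and they have the same image in $\mathbb P^2$, with $(c,c')=(3,1)$;
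- both do, with $(c,c')=(5,2)$, or $(8,5)$ if the three points are collinear.

So the dependent strata have dimension at most $m$, with at most four components of that dimension.

Next let $D_i\subset\widetilde D$ be the locus $v=v_i$, for $i=1,2$. By the same analysis, outside a substack of dimension $m-1$ it is open in a vector bundle over an open part of a $\mathbb P^4$-bundle over $[X^2/\mathbf G]$. It has dimension $m+1$, so $a(D_i)\le4+1=5$.

Finally, $W_4H^4(D_0)$ is a quotient of
$$\mathcal N=H^4_{\mathbf G}(X^2\times\mathbb P(\mathcal E)),\qquad\dim\mathcal N=14+2\cdot4+4=26.$$
So far we have $26+10+4=40$ generators. It suffices to find five independent elements of $\mathcal N$ whose restrictions to $D_0$ extend to classes on $\widetilde D$ that push forward to zero on $D$.

**Relations on the discriminant.** The stack $D_0$ is open in a vector bundle whose $H^4$ equals $\mathcal N$, since the loci removed from the base have codimension at least three. In this bundle, consider the locus where $\ell$ kills $\mathcal O(2)$ and $\ell\circ f=0$. It has codimension two and is disjoint from $D_0$. Its class is the first element. On a general fibre $\mathbb P^4$ of $\mathbb P(\mathcal E)$ it restricts to $\zeta^2\ne0$, where $\zeta$ is the hyperplane class.

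Let $\nu:\widetilde D\to Y$ be the projection and $\delta=\nu_*[\widetilde D]\in H^2(Y)$. This is the class of the discriminant, a nonconstant homogeneous polynomial, so $\delta\ne0$. For a cycle $\alpha$ of dimension $m+1$ on $\widetilde D$, consider
$$\nu^*\nu_*\alpha\cap[\widetilde D]-\nu^*\delta\cap\alpha .$$
This class pushes forward to zero on $D$. Indeed, both terms give the product of the classes of $\alpha$ and $[\widetilde D]$ in cohomology with supports in $D$.

Take $\alpha=\eta,\ \zeta,\ [D_1],\ [D_2]$, where $\eta$ is the Plücker class at $v$. The restrictions to $D_0$ come from the elements
$$\nu_*\eta-\delta\eta,\qquad\nu_*\zeta-\delta\zeta,\qquad\nu_*[D_1],\qquad\nu_*[D_2]$$
of $\mathcal N$. All four vanish on the fibre $\mathbb P^4$. The first two are independent modulo $H^4_{\mathbf G}(X^2)$, by Leray–Hirsch.

The last two lie in $H^4_{\mathbf G}(X^2)$. By Porteous' formula, $\nu_*[D_i]$ restricts on $X^2$ to $c_2(T_X-\mathcal E)$ on the $i$th factor. This class is nonzero because $c_2(T_X)$ is not a multiple of $\eta^2$. So the five elements are independent, and $a(D)\le35$. ∎

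*End of the proof of Theorem 2.1.* By Lemma 3.2, $H^{\le4}(\mathcal C^2)$ is pure in genus six. The Gysin map of the diagonal is injective, so $H^{\le4}(\mathcal M_{6,2})$ is pure too. Hence Proposition 3.5 gives the weight six Euler characteristic of $\mathcal M_{6,2}$.

Those of $\mathcal M_6$ and $\mathcal M_{6,1}$ are $1$ and $4$ [BCPS, Theorem 1.2], whereas the stable values are $3$ and $7$. With (4) and (7), this gives $\Theta_6-\Theta_\infty=-L^3(2+s_1+s_2)$, which is row $6$. ∎

## 4. Euler characteristics

### 4.1. From ordinary to compactly supported cohomology

Let $F=\sum_g\hbar^{g-1}F_g$. Let $F^c$ and $\overline F$ be the analogous series for $H_c^\bullet(\mathcal M_{g,n})$ and $H^\bullet(\overline{\mathcal M}_{g,n})$. For the moment, keep all weights and write all three series in the variables $p_n$. Put
$$\Delta_L=\sum_nL^n\hbar^n\Big(\frac n2\partial_{p_n}^2+\partial_{p_{2n}}\Big).$$
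The formula of Getzler and Kapranov [GK, Theorem 8.13] says that $\operatorname{Exp}\overline F=e^{\Delta_1}\operatorname{Exp}F^c$.

By Poincaré duality, the substitution $t\mapsto t^{-1}$, $\hbar\mapsto L^3\hbar$, $p_n\mapsto L^np_n$ fixes $\overline F$ and sends $F^c$ to $F$. It conjugates $\Delta_1$ to $\Delta_L$. Hence
$$\operatorname{Exp}\overline F=e^{\Delta_L}\operatorname{Exp}F,\qquad\operatorname{Exp}F^c=e^{\Delta_L-\Delta_1}\operatorname{Exp}F.\tag{9}$$
Both identities can now be reduced modulo $L^4$. The first proves Corollary 1.2, since $H^6(\overline{\mathcal M}_{g,n})$ is the coefficient of $L^3$ in $\overline F$.

### 4.2. Auxiliary computations with Gaussian integrals

Give $p_n,x_n,z_n$ degree $n$ and $\hbar$ degree two. We work with series in these variables and $\hbar^{-1}$ that have degree bounded below and finitely many terms in each degree.

Put $c_n=(L^n-1)\hbar^n$. Then $e^{\Delta_L-\Delta_1}f=\mathbb E_L(f(x))$, where $\mathbb E_L$ is the formal expectation for independent Gaussian variables $x_n$ with mean $p_n+c_{n/2}$ and variance $nc_n$. Here $c_{n/2}=0$ for odd $n$. This functional preserves degree. Its density is proportional to $\operatorname{Exp}Q_L$, where
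$$Q_L=\frac{(x_1-p_1)^2}{2\hbar(1-L)}+\frac{x_2-p_2}{2\hbar(1+L)}.$$
Completing the square shows that the ratio of the total masses for $Q_L$ and $Q_0$ is
$$\prod_n(1-L^n)^{1/2}\exp\Big(\frac{L^n}{2n(1+L^n)}\Big)=\operatorname{Exp}\Big(\frac{-L^2}{1-L^2}\Big).$$
Therefore, modulo $L^4$,
$$\operatorname{Exp}F^c=\mathbb E_0\big(\operatorname{Exp}(F+Q_L-Q_0+L^2)\big).\tag{10}$$

Let $q=\sum_n\frac1n\,p_n\circ Q_0$. Gaussian integration by parts reads $\mathbb E_0(\partial_{x_n}f+f\,\partial_{x_n}q)=0$.

**Lemma 4.1.** *Let $\varphi$ be a substitution $x_n\mapsto\varphi_n$, where $\varphi_n-x_n$ is a series in $x_n,x_{2n},x_{3n},\dots$ with terms of degree at least $2n$. Then*
$$\mathbb E_0(f)=\mathbb E_0\Big(f(\varphi)\,e^{q(\varphi)-q}\prod_n\partial_{x_n}\varphi_n\Big).$$

*Proof.* The degree condition makes all expressions converge. Since $\varphi$ is triangular, it is a limit of composites of substitutions that change a single variable $x$. For one of these, put $\varphi^\tau=x+\tau(\varphi-x)$. Then
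$$\partial_\tau\big(f(\varphi^\tau)\,e^{q(\varphi^\tau)-q}\,\partial_x\varphi^\tau\big)=(\partial_x+\partial_xq)\big(f(\varphi^\tau)\,e^{q(\varphi^\tau)-q}\,(\varphi-x)\big).$$
The right side has expectation zero. So the expectation at $\tau=1$ equals that at $\tau=0$. ∎

### 4.3. Proof of Theorem 1.1

Apply Lemma 4.1 to (10), calling the new variables $z_n$. The substitution is (3), with $\xi_j=\sum_k\frac{\mu(k)}kz_{jk}$. It commutes with plethysm and satisfies $\operatorname{Exp}\xi_1=y_1$. Its Jacobian is
$$\prod_np_n\circ\operatorname{Exp}(L\xi_1)=\operatorname{Exp}\Big(\sum_nL^n\xi_n\Big).$$

The terms $x_1^2$ and $x_2$ in $\hbar Q_L$ are exactly those added in $\widetilde F_0$. So Theorem 2.1 gives
$$\hbar(F+Q_L)=y_1\operatorname{Exp}(Ls_1+Ls_2)\sum_g\Theta_g\hbar^g-\frac{P_1x_1}{1-L}+C_L,$$
where
$$C_L=\frac{p_1^2}{2(1-L)}-\frac{p_2}{2(1+L)}-\frac1{1-L^2}-\hbar(1-L^3).$$
We have $x_1/(1-L)=\sum_kL^k(s_1+\dots+s_{k+1})$ and $C_L-C_0+\hbar L^2=R$. Let $w$ be the transformed integrand at $L=0$. Then
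$$\operatorname{Exp}F^c=\mathbb E_0\big(w\operatorname{Exp}(LT_1+L^2T_2+L^3T_3+R/\hbar)\big),\qquad\operatorname{Exp}(F^c|_{L=0})=\mathbb E_0(w).\tag{11}$$

It remains to identify the functional $I(f)=\mathbb E_0(wf)/\mathbb E_0(w)$. Up to terms independent of $z$,
$$q+\log w=\sum_n\frac1n\,p_n\circ\Big(\frac{y_1}{\hbar(1-\hbar)}-\frac{P_1\xi_1}\hbar\Big)=\sum_\ell\Big(\frac{y_\ell}{u_\ell}-Z_\ell z_\ell\Big).$$
Integration by parts therefore gives
$$I(y_\ell f)=u_\ell\,I\big((Z_\ell-\partial_{z_\ell})f\big).\tag{12}$$
By the recurrence for $G_\ell$, the functional $I$ satisfies (1) when the $a_\ell$ are non-negative integers, almost all zero. In each degree, both sides of (1) are polynomials in finitely many $a_\ell$. Hence $I=\langle-\rangle$.

Dividing the two identities in (11) and applying $\hbar\operatorname{Log}$ proves (2). The bracket in (2) equals $1+N_1L+N_2L^2+N_3L^3$. The coefficient of $L^3$ in its $\operatorname{Log}$ is $N_3-N_1N_2+\frac13(N_1^3-p_3\circ N_1)$, which gives the formula for $\omega_6$. ∎

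## 5. Discussion of terms in the formula

The table gives $A_1=(1-\hbar+\hbar^2)s_1+\hbar s_2+\hbar^3$. Use (12) to remove $y_1$ from $\langle T_1\rangle$, and put $\tilde\xi_j=\xi_j+\hbar^j$. The coefficient of $L$ in (2) becomes
$$\omega_2=(\hbar-1)\Big\langle\frac{P_1}2(\tilde\xi_1^{\,2}+\tilde\xi_2)-\hbar\tilde\xi_1\Big\rangle+\hbar^2P_1-\hbar+\frac{p_1^2+p_2}2 .$$
By (1),
$$\langle\tilde\xi_j\rangle=\sum_k\frac{\mu(k)}k\Big(\log(jk\hbar^{jk}Z_{jk})+\psi^{(0)}(-Z_{jk})\Big),\qquad\langle\tilde\xi_1^{\,2}\rangle=\langle\tilde\xi_1\rangle^2+\sum_k\frac{\mu(k)^2}{k^2}\psi^{(1)}(-Z_k).$$
Substituting these recovers [PW1, Theorem 1.1].

The top terms of $A_3$ reflect tautological relations. The relations $\rho_0,\rho_1,\rho_2$ appear in genus $8,7,6$, and account for the loss of $1$, $s_1$, $s_2$ in the last column of those rows.

We do not obtain a formula in weight eight. The argument of §4 does not depend on the weight, but it would need the coefficient of $L^4$ in every $\Theta_g$, and the estimates of §3 do not determine it.
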